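\documentclass[11pt,reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Des}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
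\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Polygons on Hilbert schemes and the Mumford form]{Polygons on Hilbert schemes of a $K3$ surface and the Mumford form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count closed chains of $k$ rational curves on the Hilbert schemes of points of a $K3$ surface. For primitive classes, we prove that these numbers, corrected by quasimap wall-crossing, are Fourier coefficients of the Mumford form on the moduli space of curves of genus $k+1$. The cases $k=0$ and $k=1$ are G\"ottsche's formula $1/\Delta$ and the Igusa cusp form formula $1/\chi_{10}$. As applications, we show that digons are counted by $1/\sqrt{\chi_{18}}$, and that the numbers of triangles satisfy linear relations given by the Schottky form. The result extends to all varieties of $K3^{[n]}$-type.
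\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $S$ be a $K3$ surface. In \cite{N}, Nesterov related the reduced Gromov--Witten (GW) theory of the Hilbert scheme $S^{[n]}$ to the reduced Donaldson--Thomas (DT) theory of $S\times C$. Together with \cite{OS,OPi,ObQ}, this settled the Igusa cusp form conjecture of \cite{OP}: up to a wall-crossing term, maps from a fixed elliptic curve to $S^{[n]}$ are counted by the Siegel modular form $-1/\chi_{10}$. An older formula of the same kind is due to G\"ottsche \cite{Go},
\[\sum_{n\geq0} e(S^{[n]})q^{n-1}=\frac{1}{\Delta(q)},\qquad \Delta(q)=q\prod_{r\geq1}(1-q^r)^{24}.\]

The functions $1/\Delta$ and $1/\chi_{10}$ begin an infinite sequence. By \cite{Mu}, the canonical bundle of the moduli stack $M_g$ is the thirteenth power of the Hodge line bundle. Let $\omega_0,\dots,\omega_{g-1}$ be the holomorphic differentials normalised on a system of $a$-cycles, and let $\Omega$ be the period matrix. The image of $(\omega_0\wedge\dots\wedge\omega_{g-1})^{13}$ is a holomorphic volume form $\sM_g$, defined up to a constant. It is called the \textit{Mumford form}, or the chiral measure of the bosonic string \cite{BM}. Up to constants,
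\begin{equation}\label{low}
\sM_1=\frac{d\Omega}{\Delta},\qquad \sM_2=\frac{d\Omega}{\chi_{10}},\qquad \sM_3=\frac{d\Omega}{\chi_9},\qquad \sM_4=\Res\frac{d\Omega}{J_8},
\end{equation}
where $\chi_9^2=\chi_{18}$ is the product of the even theta constants and $J_8$ is the Schottky form, see \cite{BKMP,Mo,MV}.

The genus-two reading of $\chi_{10}$ goes back to \cite{DVV}, and it was proposed in \cite{DKST} that $1/\chi_9$ counts three-centred black holes on $K3\times T^2$. To our knowledge, no counting problem in algebraic geometry has been shown to produce $\sM_g$ for $g\geq3$. The purpose of this article is to prove that curve counting on $S^{[n]}$ produces $\sM_g$ for every $g$.

\subsection{Polygons}
Let $n\geq 0$ and $\ell\in\BZ$, and let $\gamma\in H^2(S,\BZ)$ be a primitive effective class with $\gamma^2\geq-2$. We record these data as Mukai vectors,
\[\bv=(1,0,1-n),\qquad \bw=(0,\gamma,\ell).\]
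Let $R_\bw$ be the rubber Hilbert scheme of subschemes $Z\subset S\times\p^1$, relative to $0$ and $\infty$, with
\[[Z]=\gamma+n[\p^1],\qquad \chi(\CO_Z)=n+\ell.\]
This is the space of $0^+$-stable two-pointed quasimaps of genus $0$ to $S^{[n]}$. Its reduced class has dimension $2n$, so it defines a degree-preserving operator on $H^*(S^{[n]})$,
\[E_\bw=\mathrm{ev}_{\infty*}\big(\mathrm{ev}_0^*(-)\cap[R_\bw]^{\red}\big).\]
For $n\geq2$, two-pointed stable maps of genus $0$ in the corresponding class $C_\gamma+\ell A$ of \cite[Section 4.2]{N} define an operator $Q_\bw$ in the same way. The wall-crossing formula \cite[Corollary 3.8]{N} says that the two differ by a scalar,
\begin{equation}\label{wall}
E_\bw=Q_\bw+\mu_\bw\cdot\mathrm{id}.
\end{equation}
If $\gamma$ is primitive with $\gamma^2\geq-2$ but not effective, we define the operators by parallel transport from a $K3$ surface on which it is effective. By Proposition \ref{operator}, the result does not depend on any choices.

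For $k$ such vectors $\bw_i=(0,\gamma_i,\ell_i)$, we put
\begin{align*}
\DT_n(\bw_1,\dots,\bw_k)&=\tr(E_{\bw_k}\cdots E_{\bw_1}),\\
\GW_n(\bw_1,\dots,\bw_k)&=\tr(Q_{\bw_k}\cdots Q_{\bw_1}).
\end{align*}
The second number is the degree of the product of $k$ reduced classes intersected with $k$ diagonals. It is therefore the virtual number of maps to $S^{[n]}$ from a \textit{polygon}, i.e.\ a cycle of $k$ rational curves, with a prescribed class on each side. The first number counts subschemes of the product of $S$ with the polygon. For $k=0$, both are equal to $e(S^{[n]})$. For $k=1$, the polygon is a nodal cubic, and the degeneration formula identifies them with the invariants in the Igusa cusp form conjecture, see \cite{OP,ObQ}.

\subsection{Mumford form}\label{mumford}
Let $k\geq1$ and $g=k+1$. Take a cycle with $2k$ edges and double every second edge. The result is a trivalent graph $\Gamma_k$ of genus $g$. It is the dual graph of a unique stable curve with rational components, whose deformation space is a polydisc with one smoothing parameter $s_e$ for each of the $3k$ edges.

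Orient all edges along the cycle. The vanishing cycles of the $k$ single edges have the same homology class $a_0$. The vanishing cycles of the $i$-th double edge have classes $a_i$ and $a_0-a_i$. We use $a_0,\dots,a_k$ as $a$-cycles. For an even symmetric integral matrix $T$, the function
\[\bq^T=\exp(\pi \sqrt{-1}\tr(T\Omega))\]
is a unit times $\prod_e s_e^{T(e)/2}$, where $T(e)$ is the value of the quadratic form $T$ on the vanishing cycle of $e$. The form $\sM_g$ is a unit times $\prod_e ds_e/s_e^2$ \cite{Mu,BM}. We define its Fourier coefficients by
\[c_g(T)=\oint_{|s_e|=\varepsilon}\bq^{-T}\,\sM_g .\]
Let $T^\circ$ be the matrix with diagonal entries $-2$, with $T^\circ_{0i}=T^\circ_{i0}=-1$ for $i\geq1$, and with all other entries $0$. Then $T^\circ(e)=-2$ for all $e$, so $c_g(T^\circ)\neq0$. We fix the constant in $\sM_g$ by requiring $c_g(T^\circ)=(-1)^k$.

\begin{theorem}\label{main}
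Let $T$ be the Gram matrix of $\bv,\bw_1,\dots,\bw_k$, i.e.
\[T_{00}=2n-2,\qquad T_{0i}=-\ell_i,\qquad T_{ij}=\gamma_i\cdot\gamma_j\qquad (i,j\geq1).\]
For all $n\geq0$ and $k\geq1$, we have
\[\DT_n(\bw_1,\dots,\bw_k)=(-1)^{\ell_1+\dots+\ell_k}\,c_{k+1}(T).\]
\end{theorem}

\subsection{Strategy}
In Section \ref{secdesc}, we show that descendent integrals over $S^{[m]}$ against the total Chern class are moments of a Gaussian. The trace formula of \cite{CO} proves this for descendents of $H^2(S)\oplus H^4(S)$, and Markman's monodromy operators extend it to the whole Mukai lattice. Traces of this kind have been studied in \cite{QY} and, by means of Wick's theorem, in \cite{ACCX}.

In Section \ref{secpoly}, we express $\DT_n$ as a residue of an integral over a product of $g$ Hilbert schemes. The localisation argument follows \cite{N,ObQ}. The integrand has the shape of a product of vertex operators in the sense of Joyce \cite{J}.

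In Section \ref{secmum}, we evaluate the integral. Each Hilbert scheme attaches a handle to the plane of equivariant parameters. The Gaussian integral then gives the period matrix of the resulting curve and the power $\tau^{-24/2}$ of its Bergman tau function. A global argument on $M_g$ turns this power into the Mumford form. This last step is a holomorphic version of the equivalence between light-cone and covariant string measures \cite{DG}. The use of $\tau$ to compare line bundles on moduli spaces is due to Korotkin and Zograf \cite{KZ}, see also \cite{Ko}.

\subsection{Applications}
In Section \ref{secapp}, we deduce:
\begin{itemize}
\item a formula for the GW invariants of polygons;
\item the same formula for arbitrary primitive classes on varieties of $K3^{[n]}$-type;
\item a generating series for digons in terms of $1/\chi_9$;
\item linear relations between the numbers of triangles, whose coefficients are representation numbers of the lattices $E_8\oplus E_8$ and $D_{16}^+$.
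\end{itemize}
For $k=1$, Theorem \ref{main} is the known Igusa formula, and our proof is independent of \cite{OS,OPi}. We do not treat imprimitive classes, and we make no claim about the physical index of \cite{DKST}.

\subsection{Notation and conventions}
Cohomology has complex coefficients. Let $\Lambda=H^*(S,\BZ)$ with the Mukai pairing, so that $(1,\pt)=-1$. We write $I$ for the universal ideal sheaf and $\chi(G,G')$ for the $K$-theory class of $R\mathcal{H}om(G,G')$ relative to $S$. The twist of $G$ by a line bundle with first Chern class $x$ is denoted by $Ge^x$, and
\[e(We^x)=\sum_{i\geq0}c_i(W)x^{\rk W-i}.\]
The symbol $\Res_x$ is the coefficient of $x^{-1}$. The symbol $\doteq$ means equality up to a non-zero constant that depends only on $g$ and on choices of branches.

\section{Descendent integrals}\label{secdesc}

\subsection{Preliminaries}
In this section, $\bv\in\Lambda$ is arbitrary. For a $K$-theory class $G$ on $S\times B$ with fiberwise Mukai vector $\bv$, write
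\[\ch(G)\sqrt{\td_S}=\sum_{j\geq0}d_j(G),\qquad d_j(G)\in\Lambda\otimes H^{2j}(B).\]
Let $\Des_\bv$ be the graded polynomial algebra on symbols $(d_j,\lambda)$ of degree $j\geq1$, linear in $\lambda\in\Lambda_\BC$. We set $(d_0,\lambda)=(\bv,\lambda)$. An element $P\in\Des_\bv$ gives a class $P(G)\in H^*(B)$. We also allow $G$ to be a formal class whose descendents are the generators of $\Des_\bv$. The derivation $\partial(d_j,\lambda)=(d_{j-1},\lambda)$ satisfies
\[P(Ge^y)=(e^{y\partial}P)(G).\]
For $f\in\Lambda_\BC[s]$ and a power series $\kappa(s,s')$, we put
\begin{align*}
G(f)&=\sum_{j\geq0}\big(d_j(G),\partial_s^jf(0)\big),\\
\langle G\otimes G',\kappa\rangle&=\sum_{j,l\geq0}\big(d_j(G),d_l(G')\big)\,\partial_s^j\partial_{s'}^l\kappa(0,0).
\end{align*}
By Grothendieck--Riemann--Roch, $\ch\chi(G,G')=-\sum(-1)^j(d_j(G),d_l(G'))$. Hence
\begin{equation}\label{euler}
e(\chi(G,G')e^x)=\exp\big(-\langle G\otimes G',\log(x+s'-s)\rangle\big).
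\end{equation}
Exchanging $G$ with $G'$ and $x$ with $-x$ multiplies this class by $(-1)^{(\bv,\bv')}$, where $\bv'$ is the Mukai vector of $G'$.

\subsection{Gaussian formula}
Consider the series
\[\varphi(\zeta)=\sum_{r\neq0}\frac{\zeta^r}{1-q^r},\qquad |q|<|\zeta|<1.\]
It continues to a meromorphic function on $\BC^*$ with simple poles at $q^\BZ$, and
\[\varphi(q\zeta)=\varphi(\zeta)+1,\qquad \varphi(q/\zeta)=-\varphi(\zeta).\]
For a polynomial $f(s)$, write $f(t\varphi(\zeta))=\sum_rf_r\zeta^r$, and define
\[\alpha(f)=f_0,\qquad \sC(f,f')=\sum_{r\neq0}\frac{r f_rf'_{-r}}{1-q^r}.\]
The sum $\sum rf_rf'_{-r}$ is the period of an exact form, so it vanishes. Therefore $\sC$ is symmetric, and
\begin{equation}\label{Calt}
\sC(f,f')=\sum_{r\neq0}\frac{r q^r f_rf'_{-r}}{1-q^r}.
\end{equation}
We extend $\sC$ to $\Lambda_\BC[s]$ using the Mukai pairing.

\begin{definition}
Let $\BE_\bv\colon\Des_\bv\rightarrow\BC[t][[q]]$ be the linear map determined by
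\[\BE_\bv\, e^{G(f)}=\exp\big((\bv,\alpha(f))-\tfrac12\sC(f,f)\big).\]
We define $\langle P\rangle_\bv$ to be the coefficient of $q^{\bv^2/2}$ in $t^{-2}\Delta(q)^{-1}\BE_\bv P$.
\end{definition}

We have $\varphi=O(q^{1/2})$ for $|\zeta|=|q|^{1/2}$. Thus $\BE_\bv$ sends elements of degree $d$ to $t^dO(q^{d/2})$, and $\langle-\rangle_\bv$ vanishes in degrees above $\bv^2+2$.

\begin{theorem}\label{gauss}
Let $J=I\otimes L$ on $S\times S^{[m]}$, where $L\in\mathrm{Pic}(S)$, and let $\bv$ be its Mukai vector. If $P\in\Des_\bv$ and $\partial P=0$, then
\begin{equation}\label{gaussformula}
\int_{S^{[m]}}e(-\chi(J,J)e^t)\,P(J)=\langle P\rangle_\bv.
\end{equation}
\end{theorem}

\textit{Proof.} Tensoring with $L$ is an isometry of $\Lambda$, so we may assume $J=I$ and $\bv=(1,0,1-m)$. Note that $e(-\chi(I,I)e^t)=t^{-2}e(T_{S^{[m]}}e^t)$. For a subspace $U\subset\Lambda_\BC$, let $\Des(U)\subset\Des_\bv$ be generated by the $(d_j,\lambda)$ with $\lambda\in U$.

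\medskip
\noindent\textit{Step 1. The formula holds for all $P\in\Des(\pt^\perp)$.}
Let $\fa_r(\lambda)$ be the Nakajima operators, with $[\fa_r(\lambda),\fa_{r'}(\lambda')]=-r\delta_{r,-r'}\int\lambda\lambda'$, and let $\mathfrak n$ be the number of points. By \cite{CO}, see also \cite{QY}, a multiplication operator $P$ satisfies
\begin{equation}\label{COtrace}
\sum_mq^m\int_{S^{[m]}}e(T_{S^{[m]}}e^t)P=\tr(q^{\mathfrak n}WP),
\end{equation}
where
\[W=\exp\Big(t\sum_{r>0}\frac{\fa_{-r}(1)}{r}\Big)\exp\Big(-t\sum_{r>0}\frac{\fa_{r}(1)}{r}\Big).\]
Put $\fa(\zeta)=\sum_{r\neq0}\fa_r\zeta^{-r}$, and let $\iota$ be a small diagonal embedding of $S$. By \cite[Theorem 4.6]{LQW}, multiplication by the part of $\pi_*(\ch(\CO/I)\lambda\td_S)$ of cohomological degree $2i+\deg\lambda$ is the constant term of
\[-\frac{1}{(i+2)!}:\!\fa(\zeta)^{i+2}\!:(\iota_*\lambda),\]
plus a linear combination of Nakajima monomials evaluated on $\iota_*(c_2(S)\lambda)$. The latter terms vanish for $\lambda\in\pt^\perp=H^2(S)\oplus H^4(S)$. Writing $\Phi(\zeta)=\fa(\zeta)(\pt)$, we obtain for $b\in H^2(S)$ and $j\geq1$,
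\[(d_j,b)=[\zeta^0]\frac{\Phi(\zeta)^j}{j!}\fa(\zeta)(b),\qquad (d_j,\pt)=-[\zeta^0]\frac{\Phi(\zeta)^j}{j!}.\]
The operator $\fa_r(\pt)$ commutes with all of these, and $\fa_r(\pt)W=W(\fa_r(\pt)-t)$. Moving it once around the trace (\ref{COtrace}) shows that it can be replaced by the scalar $-tq^r/(1-q^r)$. In other words, $\Phi(\zeta)$ can be replaced by $t\varphi(\zeta)$.

Let $f=b+c\cdot\pt$, where $b\in sH^2(S)[s]$ and $c\in s\BC[s]$. After this replacement, $I(f)$ becomes
\[\sum_{r\neq0}\fa_r(b_r)-\alpha(c),\]
and $-\alpha(c)=(\bv,\alpha(f))$. The normalised trace of $\fa_r(\lambda)\fa_{-r}(\lambda')$ is $-r(\lambda,\lambda')/(1-q^r)$ for $\lambda,\lambda'\in H^2(S)$, and $\tr(q^{\mathfrak n}W)=q/\Delta$. By Wick's theorem,
\[\tr(q^{\mathfrak n}We^{I(f)})=\frac q\Delta\exp\big((\bv,\alpha(f))-\tfrac12\sC(f,f)\big),\]
as required.

\medskip
\noindent\textit{Step 2. The formula holds on $\Des(U)\cap\ker\partial$, if $\dim U=4$ and $U\not\subset\bv^\perp$.}
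We first show that both sides of (\ref{gaussformula}), as functionals on $\ker\partial$, are invariant under the stabiliser of $\bv$ in $O(\Lambda_\BC)$. For the right side, this is clear.

For $m\geq2$, each isometry in the stabiliser lifts to a graded ring automorphism of $H^*(S^{[m]})$ which preserves the integral and the Chern classes, and the two together fix $\ch(I)\sqrt{\td_S}$ up to a twist by $e^y$. This is Markman's theorem \cite{Ma08}, in the form of \cite[Theorem 2.4]{ObU}. Twists do not affect $\ker\partial$, so the left side is invariant.

For $m=0$, there is nothing to prove. For $m=1$, the reflection in $(1,0,1)$ and a change of sign replace $I$ by the structure sheaf of the diagonal, and $\bv$ by $\pt$. The stabiliser of $\pt$ is generated by $O(H^2(S))$ and by multiplications by $e^b$ for $b\in H^2(S)$. The former acts by ring automorphisms of $H^*(S)$, and the latter act on the diagonal as twists.

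For a general $U$, there is an isotropic vector $\lambda\in U^\perp$ with $(\lambda,\bv)=-1$. By Witt's theorem, an isometry fixing $\bv$ sends $\lambda$ to $\pt$, and hence $U$ into $\pt^\perp$. So Step 1 applies. If $U\not\subset\bv^\perp$, then $\partial$ is surjective on $\Des(U)$. Its kernels in a fixed degree therefore form a vector bundle over this open subset of the Grassmannian, and the claim follows by continuity.

\medskip
\noindent\textit{Step 3. The general case.}
Put $\sigma=(d_1,\pt)$, so that $\partial\sigma=-1$ and $\sigma(I)=0$. The map
\[N=\sum_{j\geq0}\frac{\sigma^j\partial^j}{j!}\]
is a projection onto $\ker\partial$, and $(NP)(I)=P(I)$. Let $f=a\cdot1+b+c\cdot\pt$ with $f(0)=0$, and treat its coefficients as formal variables. It is enough to prove that the series
\begin{equation}\label{two}
\sum_mQ^m\int_{S^{[m]}}e(T_{S^{[m]}}e^t)e^{I(f)},\qquad \sum_mQ^mt^2\langle Ne^{G(f)}\rangle_{(1,0,1-m)}
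\end{equation}
are equal. Give the coefficients of $a,b,c$ weights $0,1,2$. A term of weight at most $2$ involves only $1$, $\pt$ and two basis vectors of $H^2(S)$. These terms agree by Step 2. It remains to show that the logarithms of both series have only terms of weight at most $2$.

For the first series, we apply Wick's theorem to (\ref{COtrace}). The logarithm is a sum over connected graphs, whose vertices are Nakajima monomials evaluated on classes $\iota_*\lambda$. The contribution of a graph with $l$ loops is proportional to $\int_Sc_2(S)^l\prod\lambda$. It vanishes in weights above $2$, because $S$ is a surface.

For the second series, let $f_y(s)=f(s+y)$. The Gaussian variable $\sigma$ has mean $0$ and variance $0$, and its covariance with $G(f_y)$ is $\sC(s,a_y)$. Since $Ne^{G(f)}=\sum_j\sigma^j[y^j]e^{G(f_y)}$, we get
\[\BE_\bv Ne^{G(f)}=\Res_y\frac{\exp\big((m-1)\alpha(a_y)-\alpha(c_y)-\frac12\sC(f_y,f_y)\big)}{y-\sC(s,a_y)}.\]
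Make the change of variables
\[\tilde q=qe^{-\alpha(a_y)},\qquad \tilde y=y-\sC(s,a_y).\]
It depends only on $a$, and it is the identity for $a=0$. In the double residue which computes $\langle Ne^{G(f)}\rangle_\bv$, the integer $m$ now occurs only through $\tilde q^{-m}$. The second series in (\ref{two}) is therefore the value at $\tilde q=Q$, $\tilde y=0$ of
\[\frac{\partial(\log q,y)}{\partial(\log\tilde q,\tilde y)}\cdot\frac{q}{\Delta(q)}\exp\big(-\alpha(a_y)-\alpha(c_y)-\tfrac12\sC(f_y,f_y)\big).\]
Its logarithm has weight at most $2$. \qed

\medskip
Under a residue, the assumption $\partial P=0$ can be weakened.

\begin{corollary}\label{exact}
Let $Y$ be a complex manifold with a holomorphic volume form $dy$, an invertible function $t$, and a holomorphic vector field $X$ preserving both. Let $F$ be a holomorphic function on $Y$ with values in the completion of $\Des_\bv$, such that $\partial F=XF$. Then the form
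\[\Big(\int_{S^{[m]}}e(-\chi(J,J)e^t)F(J)-\langle F\rangle_\bv\Big)dy\]
is exact.
\end{corollary}

\textit{Proof.} The difference of the two functionals vanishes on $\ker\partial$ and in large degrees. It can therefore be written as $\psi\circ\partial$, where $\psi$ depends only on $t$. Then $\psi(\partial F)dy=X(\psi(F))dy$ is exact. \qed

\section{Polygon invariants}\label{secpoly}

\subsection{Two-point operator}
From now on, $\bv=(1,0,1-n)$. For any $\bw\in\Lambda$, let $J$ be a formal class with Mukai vector $\bv-\bw$. We define an operator $\sE_\bw$ on $\Des_\bv$ by
\begin{multline}\label{Edef}
(\sE_\bw P)(G)=\\ \Res_z\Res_h\Big\langle P\big(Je^{-h}-Je^{-h-z}+Ge^{-z}\big)\frac{e(\chi(G,J)e^{z-h})}{e(\chi(J,G)e^{h})}\Big\rangle_{\bv-\bw}.
\end{multline}
The bracket acts on the descendents of $J$ with $t=z$, and we expand in $|h|\ll|z|$. The operator preserves degrees.

\begin{proposition}\label{operator}
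Let $\bw=(0,\gamma,\ell)$, where $\gamma$ is primitive and $\gamma^2\geq-2$. For all $P\in\Des_\bv$, we have
\[E_\bw(P(I))=(\sE_\bw P)(I).\]
\end{proposition}

Descendents generate $H^*(S^{[n]})$ by \cite{Ma02}, so this determines $E_\bw$.

\medskip
\textit{Proof.} Both sides are deformation invariant. We may therefore assume that $\gamma=c_1(L)$, where $L$ is effective and all curves in $|L|$ are integral.

Consider the Hilbert scheme of $S\times\p^1$ relative to $S\times\infty$ with the given numerical invariants. It is proper \cite{LW}. Since $\gamma\neq0$, it has a reduced perfect obstruction theory, see \cite{MPT} and \cite[Appendix A]{N}. Let $\BC^*$ act on $\p^1$ with tangent weight $z$ at $0$. Let $F$ be the universal ideal sheaf, and let $F_0$ be its derived restriction to $S\times0$. By properness, the pushforward of $P(F_0)$ to $S^{[n]}$ against the reduced class is a polynomial in $z$.

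We apply virtual localisation, as in \cite{MNOP}. A fixed locus is a fiber product over $S^{[n]}$ of a space of $\BC^*$-invariant ideals on $S\times\mathbb A^1$ and a rubber space. Only one factor carries the class $\gamma$, and the reduced class is the product of the reduced class of this factor and the ordinary virtual class of the other. The latter vanishes unless that factor has degree zero, by the cosection of \cite[Corollary 3.2]{N}.

Two contributions remain. The rubber space $R_\bw$ contributes the insertion $\mathrm{ev}_0^*P(I)/(-z-\psi)$, whose residue in $z$ gives $-E_\bw(P(I))$. Let $V$ be the space of invariant ideals on $S\times\mathbb A^1$ of full degree. As the total residue is zero,
\begin{equation}\label{vertex}
E_\bw(P(I))=\Res_z\mathrm{ev}_*\Big(\frac{P(F_0)}{e(N^{\mathrm{vir}})}\cap[V]^{\red}\Big).
\end{equation}

The weight decomposition identifies $V$ with the scheme of flags
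\[I_0\subset I_1\subset\dots\subset I_r=I_{r+1}=\dots=I,\qquad \sum_j\chi(I/I_j)=\ell.\]
Here $I_0$ has divisorial part in $|L|$, and the other ideals have finite colength. Put $\mathbf t=e^{-z}$ and $I_{-1}=0$. Localisation on $\p^1$ gives
\begin{equation}\label{chiFF}
F_0=\sum_j(I_j-I_{j-1})\mathbf t^j,\qquad \chi_{S\times\p^1}(F,F)=\frac{\chi(F_0,F_0)}{1-\mathbf t}+\frac{\chi(I,I)}{1-\mathbf t^{-1}}.
\end{equation}
The reduced tangent class is $3-\chi_{S\times\p^1}(F,F)$. Its fixed part is
\[\sum_{j=0}^r\big(2-\chi(I_j,I_j)\big)+\big(\chi(I_0,I_1)-1\big)+\sum_{j=1}^{r-1}\big(\chi(I_j,I_{j+1})-2\big).\]
This is also the tangent class of the fiber product of the two-step nested Hilbert schemes, with the reduced obstruction theory of \cite{GT2} on the first step and the obstruction theory of \cite{GT1} on the others. The two virtual classes agree by \cite[Theorem 4.6]{Si}.

By \cite{GT1}, the virtual class of a step with colengths $m',m''$ pushes forward to
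\[c_{m'+m''}(-\chi(I',I''))\in H^*(S^{[m']}\times S^{[m'']}).\]
As $K_S$ is trivial, this correspondence vanishes for $m'\neq m''$ by \cite{CO}. Only flags with $I_1=I$ therefore contribute to (\ref{vertex}).

For these flags, $I_0=Je^{-h}$. Here $J$ is the twist by $L^{-1}$ of the universal ideal on $S^{[m]}$, where $m=n+\ell+\gamma^2/2$, and $h$ is the hyperplane class of $|L|$. The Mukai vector of $J$ is $\bv-\bw$. Since $\mathrm{Ext}^2(J,I)=0$, the class $\chi(J,I)$ is represented by a map of vector bundles $K^0\rightarrow K^1$. The space of flags, with its virtual class, is the zero locus of the induced section of $K^1e^h$ on $\p(K^0)$ \cite{GT2}. Pushing forward to $S^{[m]}\times S^{[n]}$ thus amounts to
\[f(h)\mapsto\Res_h\frac{f(h)}{e(\chi(J,I)e^h)}.\]
By (\ref{chiFF}),
\[F_0=Je^{-h}-Je^{-h-z}+Ie^{-z},\qquad N^{\mathrm{vir}}=\chi(J,J)e^z-\chi(I,J)e^{z-h}.\]
Hence (\ref{vertex}) is the expression (\ref{Edef}), with the bracket replaced by the integral over $S^{[m]}$ against $e(-\chi(J,J)e^z)$. Twisting $J$ is the same as shifting $h$, so Corollary \ref{exact} applies with $X=-\partial/\partial h$. If $m<0$, both sides are zero. \qed

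\subsection{Traces}
Put
\[g=k+1,\qquad\bv_0=\bv,\qquad\bv_i=\bv-\bw_i\quad(1\leq i\leq k).\]
Let $\mathrm{Conf}$ be the space of $2g$ distinct points $x_0,x_0',\dots,x_k,x_k'\in\BC$ modulo translations, with its linear volume form $dx$. Put $t_i=x_i-x_i'$, and let $X_i$ be the vector field which translates the pair $(x_i,x_i')$. We set $\kappa_{ii}=0$ and
\[\kappa_{ij}(s,s')=\log\frac{(x_i+s-x_j-s')(x_i'+s-x_j'-s')}{(x_i+s-x_j'-s')(x_i'+s-x_j-s')},\qquad i\neq j.\]
Introduce linear coordinates $y,z_i,h_i$ on $\mathrm{Conf}$ by
\begin{equation}\label{positions}
\begin{aligned}
x_0&=-z_1-\dots-z_k, & x_0'&=-y,\\
x_i&=-z_1-\dots-z_{i-1}-h_i,\qquad & x_i'&=x_i-z_i\quad(i\geq1).
\end{aligned}
\end{equation}
Note that $y=t_0+\dots+t_k$. Let $\BT\subset\mathrm{Conf}$ be a product of circles with
\[|y|\gg|z_1|\gg|h_1|\gg\dots\gg|z_k|\gg|h_k|.\]

\begin{proposition}\label{trace}
We have
\[(-1)^{\sum(\bv,\bw_i)}\DT_n(\bw_1,\dots,\bw_k)\doteq\oint_\BT y\,\Big\langle\exp\Big(-\sum_{i<j}\langle J_i\otimes J_j,\kappa_{ij}\rangle\Big)\Big\rangle dx,\]
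where the outer bracket applies $\langle-\rangle_{\bv_i}$ with $t=t_i$ to each formal class $J_i$.
\end{proposition}

\textit{Proof.} By \cite[Theorem 1]{Ma02}, the class of the diagonal of $S^{[n]}\times S^{[n]}$ is $c_{2n}(-\chi(I',I))$. The rank of $-\chi(I',I)$ is $2n-2$. The diagonal is thus the value at $G=I$ of
\begin{equation}\label{diagonal}
P(G)=\Res_y\,y\cdot e(-\chi(I',G)e^y)\in H^*(S^{[n]})\otimes\Des_\bv.
\end{equation}
By Proposition \ref{operator}, the trace is obtained from $\sE_{\bw_k}\cdots\sE_{\bw_1}P$ by setting $G=I'=I$ and integrating over $S^{[n]}$.

Put $J_0=I$. Place the class $J_i$ at $x_i$ and the class $-J_i$ at $x_i'$, with positions as in (\ref{positions}), and order the points as follows,
\[x_0',\ x_1',\ \dots,\ x_k',\ x_0,\ x_k,\ \dots,\ x_1.\]
Euler classes are multiplicative. Iterating (\ref{Edef}), we therefore get one factor $e(\chi(G,G')e^{x'-x})$ for each class $G$ at a point $x$ and each class $G'$ at a later point $x'$. The exceptions are the pairs $(x_i',x_i)$ with $i\geq1$, which are accounted for by the brackets. The iterated residue is the integral over $\BT$.

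The pair $(x_0',x_0)$ gives $e(-\chi(I,I)e^{t_0})$. The field $X_0$ preserves $y$ and all $t_i$, so Corollary \ref{exact} replaces the integral over $S^{[n]}$ by $\langle-\rangle_{\bv_0}$.

For $i<j$, the four factors which involve $J_i$ and $J_j$ multiply to $\pm\exp(-\langle J_i\otimes J_j,\kappa_{ij}\rangle)$, by (\ref{euler}). Each factor in which $J_j$ precedes $J_i$ gives a sign $(-1)^{(\bv_i,\bv_j)}$. There are two such factors for $i\geq1$, and there is one for $i=0$. Finally, $(\bv_0,\bv_j)\equiv(\bv,\bw_j)$ modulo $2$. \qed

\section{Mumford form}\label{secmum}

\subsection{Gaussian integral}
Let $\alpha_i$ and $\sC_i$ be the functionals of Section \ref{secdesc} with parameters $(t_i,q_i)$. Using the monomial basis in each of $g$ copies of $\BC[s]$, we regard $\alpha_i$ as a vector supported in the $i$-th block. We regard $\sC=\bigoplus\sC_i$ and the Taylor coefficients of $\kappa=(\kappa_{ij})$ as symmetric matrices.

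Let $100\delta$ be the minimal distance between the $2g$ points. For a small fixed $\varepsilon>0$, let
\[\CU=\{(x,q)\in\mathrm{Conf}\times\BC^g\ :\ |t_i||q_i|^{1/2}<\varepsilon\delta\text{ for all }i\}.\]
In the basis $(s/\delta)^j$, the entries of $\kappa$ with $j+l>0$ are $O(2^{-j-l})$. The entries of $\sC$ are $O((c\varepsilon)^{j+l})$ for an absolute constant $c$, and they vanish if $j=0$ or $l=0$. Hence $\det(1-\sC\kappa)$ and $(1-\sC\kappa)^{-1}$ converge on $\CU$.

A Gaussian vector $\xi$ with mean $\xi_0$ and covariance $-\sC$ satisfies
\[\BE\, e^{-\frac12\xi\kappa\xi}=\det(1-\sC\kappa)^{-1/2}\exp\big(-\tfrac12\xi_0\kappa(1-\sC\kappa)^{-1}\xi_0\big).\]
We apply this in each of the $24$ directions of an orthonormal basis of $\Lambda_\BC$. Put
\begin{align*}
\Pi_{ij}&=\delta_{ij}\log q_i+\alpha_i\kappa(1-\sC\kappa)^{-1}\alpha_j,\\
\nu&=\det(1-\sC\kappa)^{-12}\,dx\prod_{i=0}^k\frac{dq_i}{q_it_i^2\Delta(q_i)}.
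\end{align*}
Let $\widehat\BT\subset\CU$ be the product of $\BT$ with small circles in the variables $q_i$. Proposition \ref{trace} becomes
\begin{equation}\label{integral}
(-1)^{\sum(\bv,\bw_i)}\DT_n(\bw_1,\dots,\bw_k)\doteq\oint_{\widehat\BT}y\exp\Big(-\frac12\sum_{i,j}(\bv_i,\bv_j)\Pi_{ij}\Big)\nu.
\end{equation}

\subsection{Handles}
Fix a point of $\CU$ with all $q_i\neq0$, and write $\varphi_i$ for $t_i\varphi$ with $q=q_i$. For small $|\zeta|$ and $|q_i/\zeta|$, this function is close to $t_i(\zeta-q_i/\zeta)$. It therefore maps an annulus $\CA_i$ onto the disc $D=\{|s|<\delta\}$ as a double cover. We denote the two branch points by $\pm t_i\lambda(q_i)$, where $\lambda(q)^2=-4q+O(q^2)$.

Remove the discs $x_i+D$ and $x_i'+D$ from the sphere with coordinate $u$. Glue in $\CA_i$ by setting $u=x_i+\varphi_i$ along its outer boundary and $u=x_i'+\varphi_i$ along its inner boundary. We obtain a curve $C$ of genus $g$. The differential $\eta=du$ extends to $C$. It has a double pole at $p=\infty$ and two simple zeros in each $\CA_i$.

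In this section, $a_i$ is the positive circle in $\CA_i$. The cycle $b_i$ runs through the sphere from $x_i'$ to $x_i$ and returns through $\CA_i$. Then
\[\oint_{a_i}\eta=0,\qquad\oint_{b_i}\eta=t_i.\]
If we attach only the $i$-th handle, we get the elliptic curve $C_i=\BC^*/q_i^\BZ$ with $u=x_i+\varphi_i$. This follows from $\varphi(q\zeta)=\varphi(\zeta)+1$ and the argument principle.

Let $B$ be the Bergman bidifferential of $C$. It has a double pole with leading coefficient $1$ on the diagonal, and its $a$-periods vanish. Let $e_u$ be the vector whose $i$-th block consists of the Taylor coefficients of
\[e_u^i(s)=\frac1{u-x_i-s}-\frac1{u-x_i'-s}.\]

\begin{lemma}\label{periods}
The period matrix of $C$ satisfies $2\pi\sqrt{-1}\,\Omega=\Pi$. On the complement of the discs, we have
\[B=\Big(\frac1{(u-u')^2}+e_u\sG e_{u'}\Big)du\,du',\qquad\sG=(1-\sC\kappa)^{-1}\sC.\]
\end{lemma}

\textit{Proof.} Let $\theta$ be either $2\pi\sqrt{-1}\,\omega_j$ or $B(-,u')/du'$. Define a vector $K=(K_i)$ of functionals by
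\[K_i(f)=\frac1{2\pi\sqrt{-1}}\oint_{a_i}f(\varphi_i)\,\theta.\]
By Cauchy's formula, outside the discs we have
\[\theta=\theta_*+\sum_i\theta_i,\qquad\theta_i=K_i(e^i_u)du,\]
where $\theta_*=0$ in the first case and $\theta_*=du/(u-u')^2$ in the second.

Fix $i$. The form $\theta-\theta_i$ extends holomorphically over the two discs of the $i$-th handle. Let $F$ be its primitive, continued along $b_i$, and put $f(s)=F(x_i+s)-F(x_i'+s)$. In the first case, $f=(\kappa K)_i$. In the second case, $f=(\kappa K)_i+e^i_{u'}$.

The form $\theta_i$ is holomorphic on $C_i\setminus\CA_i$. It continues across the outer boundary of $\CA_i$ as $\theta-dF(x_i+\varphi_i)$, and across the inner boundary as $\theta-dF(x_i'+\varphi_i)$. It is thus a form $\sum c_r\zeta^{r-1}d\zeta$ on the annulus which extends from $\CA_i$ to $q_i^{-1}\CA_i$, and
\[\theta_i(\zeta/q_i)-\theta_i(\zeta)=df(\varphi_i(\zeta)),\qquad\zeta\in\CA_i.\]
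Hence $c_r=rq_i^rf_r/(1-q_i^r)$ for $r\neq0$. The forms $\theta$ and $\theta_i$ define the same functional $K_i$, since they differ on $\CA_i$ by a form pulled back from $D$. Using (\ref{Calt}), we obtain
\[K_i=c_0\alpha_i+\sC_i(f,-),\qquad \oint_{b_i}\theta=\int_{\zeta/q_i}^\zeta\theta_i+f(\varphi_i(\zeta))=c_0\log q_i+\alpha_i(f).\]
In the first case, $c_0=\delta_{ij}$, so $K=(1-\sC\kappa)^{-1}\alpha_j$. In the second case, $c_0=0$, so $K=\sG e_{u'}$. Both claims follow. \qed

\subsection{Tau function}
Let $\CH$ be the moduli stack of triples $(C,p,\eta)$, where $C$ is smooth of genus $g$, and $\eta$ has a double pole at $p$ and no other poles. It has dimension $4g-1$. Let $\CH^\circ\subset\CH$ be the locus where the zeros of $\eta$ are simple. The periods of $\eta$ over a basis of $H_1(C,\{\text{zeros}\};\BZ)$ are local coordinates on $\CH^\circ$. Let $dV$ be their volume form. Given a symplectic basis of $H_1(C,\BZ)$ and a local primitive $u$ of $\eta$, put
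\[B_\reg=\Big(B-\frac{du\,du'}{(u-u')^2}\Big)\Big|_{u=u'}.\]

We use the following facts about the \textit{Bergman tau function}, see \cite{KaK} and also \cite{KK,Ko}. It is a nowhere vanishing holomorphic function $\tau$ of a point of $\CH^\circ$ and a symplectic basis, defined up to a root of unity of bounded order.
\begin{enumerate}
\item[(a)] The derivative of $\log\tau$ with respect to a period is the integral of $-B_\reg/(2\pi\sqrt{-1}\,\eta)$ over the dual cycle in the complement of the zeros. In particular, the derivative with respect to the value of $u$ at a zero is $-\Res B_\reg/\eta$ at that zero.
\item[(b)] A change of the symplectic basis multiplies $\tau$ by the usual automorphy factor $\det(c\Omega+d)$.
\item[(c)] The function $\tau^{12}$ is homogeneous of degree $3g$ in $\eta$.
\end{enumerate}
Let $x$ be a local coordinate, and let $u_j$ be the $j$-th derivative of $u$ at a simple zero of $\eta$. The quadratic differential $B_\reg+\frac16\{u,x\}dx^2$ is holomorphic, where $\{u,x\}$ is the Schwarzian derivative. A direct calculation gives
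\begin{equation}\label{schwarz}
\Res\frac{\{u,x\}dx^2}{du}=\frac14\Big(\frac{u_4}{u_2^2}-\frac{u_3^2}{u_2^3}\Big).
\end{equation}

The differential $\eta$ is determined by its polar part, which is a non-zero tangent vector $\xi\in T_pC$, and by its $a$-periods. Let $da$ be the product of the differentials of the $a$-periods. Then $dV/da$ is a volume form on the locus where these periods vanish.

\begin{proposition}\label{nutau}
On the part of $\CU$ where all $q_i\neq0$, we have
\[\nu\doteq\tau^{-12}\,dV/da.\]
\end{proposition}

\textit{Proof.} Let $\tau_i$ be the tau function of $C_i$. We first show that
\begin{equation}\label{factor}
\tau\doteq\det(1-\sC\kappa)\prod_i\tau_i.
\end{equation}
Integrate $e_u\otimes e_u\,du/(2\pi\sqrt{-1})$ over the boundaries of the two discs of the $i$-th handle. For $j\neq i$, the $(i,j)$ block of the result is
\[e^j_{x_i+s}(s')-e^j_{x_i'+s}(s')=X_i\kappa_{ij}(s,s').\]
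The $(i,i)$ block vanishes, because the integrand decays at infinity. The blocks not involving $i$ vanish, because the integrand is holomorphic in the discs. The integral is therefore $X_i\kappa$. By (a) and Lemma \ref{periods},
\[X_i\log\tau=-\tr(\sG\,X_i\kappa)=X_i\log\det(1-\sC\kappa).\]
So the ratio of the two sides of (\ref{factor}) depends only on the $t_i$ and $q_i$.

Now move the handles far away from each other. Then $\kappa\rightarrow0$ and $\det(1-\sC\kappa)\rightarrow1$, locally uniformly in $t_i$ and $q_i$. By Lemma \ref{periods}, the difference of the forms $B_\reg$ of $C$ and $C_i$ tends to zero on the boundary of $\CA_i$. It is holomorphic on $\CA_i$, so it tends to zero there too. By (a), the derivatives of $\log(\tau/\tau_i)$ with respect to $t_i$ and $q_i$ are given by contour integrals of this difference, divided by $\eta$, inside $\CA_i$. They tend to zero. The ratio is therefore constant on an open set, and (\ref{factor}) follows by analytic continuation.

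We next compute $\tau_i$. By (c), we may take $t=1$, so that $u=\varphi$. Let $x=\log\zeta$, let a prime denote $d/dx$, and let a dot denote $q\,d/dq$. The function $\varphi+\frac12$ is minus the logarithmic derivative of the odd theta function, so the heat equation gives
\[\dot u=\tfrac12u''-(u+\tfrac12)u'.\]
Along the critical point with critical value $\lambda(q)$, this implies
\[\dot\lambda=\frac{u_2}2,\qquad\dot u_2=\frac{u_4}2-\frac{u_3^2}{2u_2}.\]
On the elliptic curve,
\[B_\reg=\big(-\tfrac1{12}E_2-\tfrac16\{u,x\}\big)dx^2,\qquad E_2=\dot\Delta/\Delta.\]
The two critical values are opposite, and so are the two residues of $B_\reg/\eta$. By (a) and (\ref{schwarz}),
\[12\frac{\dot\tau_i}{\tau_i}=-24\dot\lambda\Res\frac{B_\reg}\eta=E_2+\frac12\Big(\frac{u_4}{u_2}-\frac{u_3^2}{u_2^2}\Big)=E_2+\frac{\dot u_2}{u_2}.\]
Hence $\tau_i^{12}\doteq t_i^3\Delta(q_i)\dot\lambda(q_i)$.

Finally, the periods of $\eta$ are the $t_i$ and the differences of the values $x_i\pm t_i\lambda(q_i)$. Therefore
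\[dV/da\doteq dx\prod_it_i\dot\lambda(q_i)\frac{dq_i}{q_i}.\]
Dividing by the twelfth power of (\ref{factor}), we obtain $\nu$. \qed

\medskip
Let $\varpi$ be the pullback of the canonical symplectic form of $T^*C$ along $(p,\xi)\mapsto(p,\xi^{-1})$. It is a relative $2$-form over $M_g$, so $\sM_g\wedge\varpi$ is a volume form on the space of triples $(C,p,\xi)$.

\begin{proposition}\label{taumumford}
For $g\geq2$, we have
\[\tau^{-12}dV\doteq\sM_g\wedge\varpi\wedge da.\]
In particular, $\nu$ is a constant multiple of the pullback of $\sM_g\wedge\varpi$.
\end{proposition}

\textit{Proof.} Consider the ratio
\[\rho=\frac{dV}{\tau^{12}\,\sM_g\wedge\varpi\wedge da}.\]
A change of the symplectic basis multiplies $\tau^{12}$, $\sM_g$ and $da$ by the powers $12$, $-13$ and $1$ of $\det(c\Omega+d)$. These cancel. The degrees of $dV$, $\tau^{12}$, $\varpi$ and $da$ with respect to the scaling of $\eta$ are $4g-1$, $3g$, $-1$ and $g$. These cancel too. Hence some power $\rho^N$ is a scale-invariant holomorphic function on $\CH^\circ$.

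We show that it extends to $\CH$. The only boundary stratum of codimension one is the one where $\eta$ has a single double zero. Near such a point, we can write
\[\eta=(x^2-\epsilon^2)dx,\]
where $\epsilon^2$ is a holomorphic function on $\CH$. The period between the two zeros is $\sigma=-4\epsilon^3/3$. As the remaining coordinates, we take the absolute periods and the relative periods measured from $x=0$. These are holomorphic on $\CH$, so $dV=O(\epsilon)$. Their dual cycles stay away from the two zeros, so the corresponding derivatives of $\log\tau$ are bounded. By (a) and (\ref{schwarz}),
\[\frac{\partial\log\tau}{\partial\sigma}=-\frac1{48\epsilon^3}+O(\epsilon^{-1})=\frac1{36\sigma}+O(\epsilon^{-1}).\]
Since $d\sigma=-2\epsilon\,d(\epsilon^2)$, the function $|\tau^{12}/\epsilon|$ is bounded above and below. Thus $\rho^N$ is bounded, and it extends.

Fix $C$. Modulo scaling, the pairs $(p,\eta)$ form the total space of the vector bundle $H^0(K_C)\otimes K_C$ over $C$. Holomorphic functions on it are constant, because negative powers of $K_C$ have no sections. So $\rho^N$ descends to $M_g$. For $g\geq3$, it is constant, since the boundary of the Satake compactification has codimension at least two.

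For $g=2$, the construction of $C$ extends over $q_i=0$. There, $\CA_i$ degenerates to a node with smoothing parameter $\lambda(q_i)^2$, and the map from $\CU$ to the space of stable triples $(C,p,\xi)$ is \'etale along $q=0$. Both $\nu$ and $\sM_2\wedge\varpi$ have poles of order exactly two along $q_i=0$. By Proposition \ref{nutau}, $\rho^N$ extends across an open subset of the divisor of irreducible nodal curves. By Thullen's theorem, it extends across the whole of this divisor. The moduli space of stable curves of genus two without separating nodes is the complement of a point in the projective quotient of binary sextics. Hence $\rho^N$ is constant. \qed

\subsection{Proof of Theorem \ref{main}}
On the torus $\BT$, we have
\[|x_0'-x_0|\gg|x_1-x_0|\gg|x_1'-x_0|\gg\dots\gg|x_k-x_0|\gg|x_k'-x_0|.\]
The marked sphere is thus close to a chain of projective lines, whose components carry the points
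\[\{p,x_0'\},\ \{x_1\},\ \{x_1'\},\ \dots,\ \{x_k\},\ \{x_k',x_0\}.\]
Identify $x_i$ with $x_i'$ for all $i$. The dual graph of the result is $\Gamma_k$, with one more vertex inserted in a single edge to carry $p$. Let $Y$ be the space of triples $(C,p,\xi)$, where $(C,p)$ is smooth and lies in a small deformation polydisc of this pointed curve. For suitable radii, $\widehat\BT$ maps to $Y$.

The vanishing cycles of the single edges have class $a_0$, and those of the $i$-th double edge have classes $a_i$ and $a_0-a_i$. The linear map $a_i\mapsto\bv_i$ sends $a_0-a_i$ to $\bw_i$. Taking $a_0$ and the $a_0-a_i$ as the basis of Section \ref{mumford}, we deduce from Lemma \ref{periods} that the exponential in (\ref{integral}) is $\bq^{-T}$. By Proposition \ref{taumumford}, the integrand of (\ref{integral}) is a constant multiple of the pullback of
\[(t_0+\dots+t_k)\,\bq^{-T}\,\sM_g\wedge\varpi.\]
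This is a single-valued holomorphic form of top degree on $Y$, where $t_i$ is the $b_i$-period of the differential with polar part $\xi$ and vanishing $a$-periods.

The space $Y$ is homotopy equivalent to a torus of dimension $3g-1$. Its top homology is generated by a torus which fibers over $\{|s_e|=\varepsilon\}$, such that in a fiber $p$ runs over $a_0$ and $\xi$ runs over a circle. The class of $\widehat\BT$ is a multiple of this generator, and the multiple does not depend on $T$.

In a local coordinate, $\varpi=-\xi^{-2}d\xi\wedge dp$. By the Riemann bilinear relations, $t_i=\pm2\pi\sqrt{-1}\,\omega_i(\xi)$, with a sign independent of $i$. Hence
\[(t_0+\dots+t_k)\varpi\doteq\frac{d\xi}\xi\wedge(\omega_0+\dots+\omega_k).\]
Since $\oint_{a_0}\omega_i=\delta_{0i}$, the integral of this form over a fiber is constant. We conclude that
\[(-1)^{\sum\ell_i}\DT_n(\bw_1,\dots,\bw_k)=C_k\cdot c_g(T)\]
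for a constant $C_k$ which depends only on $k$.

To find $C_k$, let $n=0$, $\ell_i=1$ and $\gamma_i^2=-2$. Then $\bv_i^2=-2$, and (\ref{Edef}) gives
\[E_{\bw_i}=\Res_z\Res_h\frac{z-h}{z^2h}=1.\]
In this case $T(e)=-2$ for all edges, so $c_g(T)$ is the leading coefficient of $\bq^{-T}\sM_g$. It does not depend on $T_{ij}$ for $1\leq i<j$, because the cross-ratio $\exp\kappa_{ij}(0,0)$ tends to $1$ at the centre of the polydisc. Thus $c_g(T)=c_g(T^\circ)=(-1)^k$, and $C_k=1$. \qed

\section{Applications}\label{secapp}

\subsection{Rational polygons on $S^{[n]}$}
The string equation gives $Q_\bw(1)=0$. The wall-crossing term in (\ref{wall}) is therefore
\[\mu_\bw=\sE_\bw(1).\]
A closed formula for it is given in \cite{ObQ}. For a subset $K\subset\{1,\dots,k\}$, let $T_K$ be the Gram matrix of $\bv$ and the $\bw_i$ with $i\in K$. Let $c_1(2n-2)$ be the coefficient of $q^{n-1}$ in $1/\Delta$. Expanding the product of the operators $E_{\bw_i}-\mu_{\bw_i}$, we obtain the following result.

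\begin{corollary}\label{corGW}
For $n\geq2$, we have
\[\GW_n(\bw_1,\dots,\bw_k)=\sum_{K}(-1)^{\sum_{i\in K}(\bv,\bw_i)}\,c_{|K|+1}(T_K)\prod_{i\notin K}(-\mu_{\bw_i}).\]
\end{corollary}

\subsection{Varieties of $K3^{[n]}$-type}
Let $n\geq2$. Call $\bw\in\Lambda$ \textit{admissible}, if $\bw^2\geq-2$ and the vectors $\bv,\bw$ span a primitive sublattice of rank two. Since $\Lambda$ is unimodular and contains two hyperbolic planes, some isometry $\phi$ fixing $\bv$ sends $\bw$ to a vector $(0,\gamma,\ell)$ with $\gamma$ primitive. Let $\phi_*$ be Markman's lift of $\phi$ to $H^*(S^{[n]})$. We put
\[E_\bw=\phi_*^{-1}E_{\phi\bw}\phi_*,\qquad Q_\bw=\phi_*^{-1}Q_{\phi\bw}\phi_*,\qquad\mu_\bw=\mu_{\phi\bw}.\]

These operators describe all primitive classes on all projective varieties $X$ of $K3^{[n]}$-type, including smooth moduli spaces of sheaves of higher rank. Indeed, a pair $(X,\beta)$ with $\beta$ primitive deforms to a pair $(S^{[n]},C_\gamma+\ell A)$ with $\gamma$ primitive, see \cite{ObNL}. By \cite{Ma08,Ma10}, every monodromy operator of $S^{[n]}$ is of the form $\phi_*$, possibly composed with the sign $(-1)^j$ on $H^{2j}$, and this sign commutes with $Q_\bw$. After parallel transport to $S^{[n]}$, the two-point operator of $(X,\beta)$ is therefore $Q_\bw$ for an admissible $\bw$.

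\begin{theorem}
Theorem \ref{main} and Corollary \ref{corGW} hold for all admissible $\bw_1,\dots,\bw_k$, where $T$ is the Gram matrix of $\bv,\bw_1,\dots,\bw_k$ and $\ell_i=-(\bv,\bw_i)$.
\end{theorem}

\textit{Proof.} Section \ref{secmum} uses only the Gram matrix, so it is enough to extend Proposition \ref{trace}. Let $\CJ\subset\Des_\bv$ be the ideal of all $P$ such that $(\partial^jP)(I)=0$ for every $j\geq0$. We have $\Des_\bv=(\ker\partial)[\sigma]$, where $\sigma=(d_1,\pt)$. Hence $\CJ$ is generated by $\CJ\cap\ker\partial$, and it is preserved by $\phi$. Moreover, the kernel of $\partial$ on $\Des_\bv/\CJ$ is $H^*(S^{[n]})$, and $\phi$ acts on it by $\phi_*$.

The operator $\sE_\bw$ commutes with $\partial$. Indeed, twisting the argument of $P$ in (\ref{Edef}) is the same as twisting both $G$ and $J$, and twisting $J$ only shifts $h$. For $\bw=(0,\gamma,\ell)$, Proposition \ref{operator} then shows that $\sE_\bw$ preserves $\CJ$ and induces $E_\bw$ on $H^*(S^{[n]})\subset\Des_\bv/\CJ$. Since $\sE_{\phi\bw}=\phi\,\sE_\bw\phi^{-1}$, the same holds for all admissible $\bw$.

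The element (\ref{diagonal}) satisfies
\[\partial P=-c_{2n-1}(-\chi(I',G)),\qquad\partial^2P=0.\]
The class $c_{2n-1}(-\chi(I',I))$ vanishes by \cite[Theorem 1]{Ma02}. So $P$ lies in the kernel of $\partial$ modulo $\CJ$, and the proof of Proposition \ref{trace} applies without change. \qed

\subsection{Genus two}
For $k=1$, write $\bq^T=\tilde q^{\,n-1}q^{\gamma^2/2}p^\ell$. Up to units, the smoothing parameters are $p$, $q/p$ and $\tilde q/p$. By (\ref{low}), Theorem \ref{main} reads
\[\sum_{n,\,\gamma^2,\,\ell}\DT_n(\bw)(-p)^\ell q^{\gamma^2/2}\tilde q^{\,n-1}=-\frac1{\chi_{10}(p,q,\tilde q)},\qquad|q|,|\tilde q|\ll|p|\ll1.\]
This is the Igusa cusp form formula. In particular, its Siegel modularity comes from the curve of genus two constructed in Section \ref{secmum}.

\subsection{Genus three}
For $k=2$, write
\[\bq^T=\tilde q^{\,n-1}q_1^{\gamma_1^2/2}q_2^{\gamma_2^2/2}p_1^{\ell_1}p_2^{\ell_2}\,y^{\gamma_1\cdot\gamma_2}.\]
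Let $s,s'$ be the smoothing parameters of the two single edges. Up to units, the other four parameters are $p_i$ and $q_i/p_i$, and $\tilde q=ss'p_1p_2$. The function $y-1$ vanishes for $s=s'=0$. By the cross-ratio in Lemma \ref{periods} and by symmetry, its derivatives in $s$ and $s'$ are non-zero. In the region $|s|\ll|s'|$, we can therefore use $\tilde q,q_i,p_i$ and $y-1$ as coordinates. By (\ref{low}), we obtain the following result.

\begin{corollary}
Fix $r=\gamma_1\cdot\gamma_2$. For a normalisation of $\chi_9$ which is independent of $r$, we have
\[\sum_{n,\,\gamma_i^2,\,\ell_i}\DT_n(\bw_1,\bw_2)\,\tilde q^{\,n-1}\prod_{i=1}^2(-p_i)^{\ell_i}q_i^{\gamma_i^2/2}=\mathop{\Res}_{y=1}\frac{dy}{y^{r+1}\chi_9}.\]
Here $1/\chi_9$ is first expanded in $\tilde q$, and the residues are then expanded in $|q_i|\ll|p_i|\ll1$.
\end{corollary}

\subsection{Schottky relations}
For $g\geq4$, the matrix $T$ has more independent entries than the dimension of $M_g$, and the invariants satisfy relations. Let
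\[F=\sum_{T'\geq0}a(T')\bq^{T'}\]
be a Siegel modular form of degree $g$ which vanishes on Jacobians. Integrating $F\bq^{-T}\sM_g=0$, we get
\[\sum_{T'}a(T')\,c_g(T-T')=0.\]
The sum is finite, because $c_g$ vanishes on matrices with a diagonal entry less than $-2$.

For $g=4$, the Schottky form is proportional to the difference of the theta series of $E_8\oplus E_8$ and $D_{16}^+$ \cite{Ig}. The lattice $H^2(S,\BZ)$ contains three hyperbolic planes, so every even symmetric $4\times4$ matrix $T$ with diagonal entries at least $-2$ occurs in Theorem \ref{main}. Let $\DT(T)$ be the corresponding number of triangles, and put $\DT(T)=0$ for all other $T$.

\begin{corollary}
Let $r_L(T')$ be the number of quadruples of vectors in a lattice $L$ with Gram matrix $T'$. For every even symmetric $4\times4$ matrix $T$, we have
\[\sum_{T'}(-1)^{T'_{01}+T'_{02}+T'_{03}}\big(r_{E_8\oplus E_8}(T')-r_{D_{16}^+}(T')\big)\,\DT(T-T')=0.\]
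\end{corollary}

\end{document}
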